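\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand\Prob{{\mathbb P}}
\newcommand\ee{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Conf{\operatorname{Conf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}

\begin{document}

\title[Quasi-symmetries without integrability or growth conditions]{Quasi-Symmetries of Determinantal Point Processes without Integrability or Growth Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a determinantal point process with a smooth Hermitian kernel, in any dimension, is quasi-invariant under compactly supported diffeomorphisms as soon as its reproducing kernel space has the strong unique continuation property (Theorem \ref{main-smooth}). No integrable or holomorphic structure is needed. The theorem covers all real-analytic Hermitian kernels on connected domains, as well as free fermions in smooth potentials bounded from below. For projections with the division property, we remove the growth condition from Bufetov's theorems and extend them from the line to the plane. The Radon--Nikodym derivative remains a regularized multiplicative functional, both for continuous (Theorem \ref{main-cont}) and for discrete (Theorem \ref{main-discr}) phase spaces.
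\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline of the results.}
Olshanski \cite{Ol} proved that finite permutations preserve the measure class of the Gamma kernel process, and asked how the quasi-invariance of a determinantal measure can be recognized from its kernel. Bufetov \cite[Theorems 1.4, 1.6]{B18} found a sufficient condition on the real line. The kernel $\Pi$ should define an orthogonal projection whose range has the \emph{division property}: a function vanishing at $p$ can be divided by $x-p$ without leaving the range. In the continuous case the kernel should also be sufficiently smooth and satisfy
\begin{equation}\label{growth}
\int\frac{\Pi(x,x)}{1+|x|^2}\,d\mu(x)<\infty ,
\end{equation}
while in the discrete case $(1+x^2)^{-1}$ should be summable over the phase space. The Radon--Nikodym derivative is then a regularized multiplicative functional.

This result was applied to de Branges spaces, under the same growth condition, in \cite{BS}. Conversely, on the line the division property essentially forces the kernel to be integrable \cite{BR} and to come from a de Branges space \cite{Ro}. In the complex domain, the Ginibre process was treated by Ghosh and Peres \cite{GP} and by Osada and Shirai \cite{OS}. Bufetov and Qiu \cite{BQ} treated Fock spaces with weight $e^{-2\psi}$, where $\Delta\psi$ lies between two positive constants, and a class of Bergman spaces on the disc. Bufetov, Fan and Qiu \cite{BFQ} treated Bergman spaces, and their polyanalytic analogues, on domains that carry a nonconstant bounded holomorphic function. For strict contractions see Camilier and Decreusefond \cite{CD}. Every projection in this list has a range whose elements can be multiplied or divided by suitable holomorphic functions.

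We go beyond these results in two directions. First, quasi-invariance requires no algebraic structure of this kind. By Theorem \ref{main-smooth} it follows, in any dimension and for projections and contractions alike, from strong unique continuation. To our knowledge this is new already for the Fermi ball in $\R^d$, $d\ge2$, for the Fock space in $\C^d$, $d\geq 2$, and for the higher Landau levels in the plane.

Second, when the division property does hold, Theorems \ref{main-cont} and \ref{main-discr} give the product formula for the Radon--Nikodym derivative with no growth or smoothness condition, on the plane as well as on the line. In particular, the formula holds for de Branges spaces of arbitrary growth and for Fock spaces with an arbitrary positive continuous weight.

\subsection{Reproducing kernels and determinantal point processes}
\subsubsection{Spaces and kernels}
Let $E$ be a locally compact separable metric space; its relatively compact subsets are called \emph{bounded}. Let $\mu\ne0$ be a $\sigma$-finite Borel measure on $E$, and let $U\subset E$ be a Borel set with $\mu(E\setminus U)=0$. The following assumption is in force throughout.

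\begin{assumption}\label{ass-ker}
$H$ is a separable complex Hilbert space of Borel functions on $U$ with continuous point evaluations $\varphi(x)=\langle\varphi,v_x\rangle$ and reproducing kernel $K(x,y)=\langle v_y,v_x\rangle$. For all $\varphi\in H$ and all bounded Borel sets $B$,
\begin{equation}\label{contr}
\int|\varphi|^2d\mu\le\|\varphi\|_H^2,\qquad \int_BK(x,x)\,d\mu(x)<\infty .
\end{equation}
\end{assumption}

Then $K$ is the kernel of a locally trace class positive contraction in $L_2(E,\mu)$. It defines a determinantal measure $\Prob=\Prob_H$ on the space $\Conf(E)$ of locally finite subsets of $E$. If $\mu$ has full support, every continuous kernel of such a contraction arises in this way. If the first inequality in \eqref{contr} is always an equality, we speak of the \emph{projection case} and write $L,\Pi$ for $H,K$.

\subsubsection{Palm subspaces}
A closed subspace $N\subset H$ again satisfies Assumption \ref{ass-ker}; we write $K_N$, $\Prob_N$, $\ee_N$ for its kernel, measure and expectation. An \emph{$l$-tuple} $p=(p_1,\dots,p_l)$ always consists of distinct points of $U$ and is regarded as a set when convenient. Put
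$$
H(p)=\{\varphi\in H:\varphi|_p=0\},\quad \Prob^p=\Prob_{H(p)},\quad \rho_l(p)=\det\big(K(p_i,p_j)\big)_{i,j=1}^l .
$$
The measures $\Prob^p$ are the reduced Palm measures of $\Prob$. Since $\rho_l(p)$ is a Gram determinant, it is positive exactly when $H(p)$ has codimension $l$.

\subsubsection{Admissible automorphisms}
We write $\ll$ for absolute continuity and $\sim$ for equivalence of measures, and put $\nu\circ F(A)=\nu(F(A))$. A Borel automorphism $F$ of $E$ is \emph{admissible} if it is the identity outside a bounded set and $\mu\circ F\sim\mu$. We set $j_F=d\mu\circ F/d\mu$ and let $F$ act on tuples and configurations pointwise. Compactly supported diffeomorphisms are admissible whenever $\mu$ belongs to the Lebesgue class.

\subsection{The main result for smooth kernels.}
A smooth function is \emph{flat} at $p$ if it vanishes at $p$ together with all its derivatives.

\begin{assumption}\label{ass-uc}
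$E$ is a smooth manifold of positive dimension, $U$ is open, $\mu$ gives zero mass to every smooth hypersurface, and $K\in C^\infty(U\times U)$. For $\mu$-almost every $p$, no nonzero function in $H$ is flat at $p$.
\end{assumption}

\begin{theorem}\label{main-smooth}
Under Assumptions \ref{ass-ker} and \ref{ass-uc} the following statements hold.
\begin{enumerate}
\item For each natural $l\le\dim H$ there is a set of $l$-tuples, of full $\mu^{\otimes l}$-measure, on which $\rho_l>0$ and the measures $\Prob^p$ are pairwise equivalent. In the projection case, $\Prob_N\sim\Prob_{N'}$ for any two closed subspaces of the same finite codimension; in particular, $\Prob^p\sim\Prob^q$ whenever $\rho_l(p)\rho_l(q)>0$.
\item Let $F$ be admissible and equal to the identity outside a bounded Borel set $V$. Then $\Prob\circ F\sim\Prob$, and almost surely, with $X\cap V=q=\{q_1,\dots,q_l\}$,
\begin{equation}\label{rn}
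\frac{d\Prob\circ F}{d\Prob}(X)=\frac{d\Prob^{F(q)}}{d\Prob^{q}}(X\setminus q)\cdot\frac{\rho_l(F(q))}{\rho_l(q)}\cdot\prod_{i=1}^lj_F(q_i).
\end{equation}
\item Let $V$ be a bounded Borel set. Given $X\setminus V$ and the number $l$ of particles in $V$, the conditional law of these particles, listed in random order, is almost surely equivalent to $\mu^{\otimes l}$ on $V^l$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{analytic}
A determinantal point process on a connected open subset of $\R^d$ whose kernel, with respect to a Radon measure of the Lebesgue class, is Hermitian and real-analytic is quasi-invariant under all compactly supported diffeomorphisms.
\end{corollary}

In this generality the derivative is obtained from the kernel as a limit of ratios of determinants. Georgii and Yoo \cite{GY} used ratios of this type to describe conditional intensities.

\begin{proposition}\label{det-formula}
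In the setting of Theorem \ref{main-smooth}(2), let $B_n\supset V$ be bounded Borel sets increasing to $E$, with $\mu(E\setminus B_n)>0$. Then the series of kernels $G_n=K+K\chi_{B_n}K+K\chi_{B_n}K\chi_{B_n}K+\cdots$ converges, and, almost surely and in $L_1(\Prob)$,
$$
\frac{d\Prob\circ F}{d\Prob}(X)=\prod_{x\in X\cap V}j_F(x)\cdot\lim_{n\to\infty}\frac{\det\big(G_n(F(x),F(y))\big)_{x,y\in X\cap B_n}}{\det\big(G_n(x,y)\big)_{x,y\in X\cap B_n}} .
$$
\end{proposition}

{\bf Remark.} Smoothness alone does not suffice. On $(0,3)$, let $L$ be spanned by $1$ and a bounded smooth function $f$ that vanishes on $(0,1]$ and is strictly increasing afterwards. The two particles have joint density proportional to $|f(x)-f(y)|^2$. They can both lie in $(2,5/2)$ but cannot both lie in $(0,1)$, so quasi-invariance fails.

{\bf Remark.} For contractions the exceptional set in statement (1) cannot be dropped. On $(-1,1)$ take $K(x,y)=\frac32xy+\frac14$. The empty configuration has positive $\Prob^p$-measure for $p\ne0$, but not for $p=0$. Also, Palm measures of different orders, which are equivalent in the setting of \cite{BFQ}, can be mutually singular in ours \cite{OS}.

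\subsection{The division property: the continuous case.}
In this subsection and the next we take $E=\C$ and consider the projection case. A measure on $\R$ is regarded as a measure on $\C$. The following condition is the main assumption of \cite{B18}; as shown there, projections with integrable kernels satisfy it.

\begin{assumption}\label{ass-div}
Every $\varphi\in L$ vanishing at a point $p\in U$ has the form $\varphi(x)=(x-p)\psi(x)$, $x\in U$, with $\psi\in L$.
\end{assumption}

For $l$-tuples $p,q$, a number $R\geq1$ and a configuration $X$ disjoint from $p\cup q$, put
\begin{gather*}
h_p(x)=\prod_{i=1}^l(x-p_i),\qquad \theta_R(x)=\max\big(0,\min(1,2-|x|/R)\big),\\
\Psi_R(p,q;X)=\prod_{x\in X}\left|\frac{h_p(x)}{h_q(x)}\right|^{2\theta_R(x)} .
\end{gather*}

\begin{theorem}\label{main-cont}
Let $\mu$ have no atoms, and let $L\subset L_2(\C,\mu)$ satisfy Assumptions \ref{ass-ker} and \ref{ass-div}. For every natural $l\le\dim L$ and all $l$-tuples $p,q$ we have $\rho_l(p)>0$, $\Prob^p\sim\Prob^q$, and
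\begin{equation}\label{product}
\frac{d\Prob^p}{d\Prob^q}=\lim_{R\to\infty}\frac{\Psi_R(p,q;\cdot)}{\int\Psi_R(p,q;Y)\,d\Prob^q(Y)}\qquad\text{in }L_1(\Prob^q).
\end{equation}
Statements (2) and (3) of Theorem \ref{main-smooth} hold, the first factor in \eqref{rn} being given by \eqref{product}.
\end{theorem}

{\bf Remark.} In \cite{B18} the product is cut off sharply at $|x|=R$. Under the assumptions made there the two limits agree, being the same Radon--Nikodym derivative. Without \eqref{growth} we make no claim about sharp cutoffs.

\subsection{The division property: the discrete case.}
Let $U\subset\C$ have no accumulation points, and let $\mu$ be the counting measure on $U$. Every closed subspace of $\ell_2(U)$ satisfies Assumption \ref{ass-ker}.

\begin{theorem}\label{main-discr}
Let a closed subspace $L\subset\ell_2(U)$ satisfy Assumption \ref{ass-div}. Let $V\subset U$ be a finite set that supports no nonzero function of $L$, and let $\sigma$ be a permutation of $V$. Then $\Prob\circ\sigma\sim\Prob$. For $q\subset V$ put $C_q=\{X:X\cap V=q\}$. If $\Prob(C_q)>0$, then, in $L_1(C_q,\Prob)$,
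\begin{equation}\label{product-discr}
\frac{d\Prob\circ\sigma}{d\Prob}(X)=\Prob(C_{\sigma(q)})\lim_{R\to\infty}\frac{\Psi_R(\sigma(q),q;X\setminus q)}{\int_{C_q}\Psi_R(\sigma(q),q;Y\setminus q)\,d\Prob(Y)} .
\end{equation}
Thus, if $L$ contains no nonzero finitely supported function, every finite permutation of $U$ preserves the class of $\Prob$.
\end{theorem}

\subsection{Examples.}\label{examples}

{\it Analytic kernels.} Corollary \ref{analytic} applies to the stationary kernel $\int e^{2\pi i(x-y)\cdot\xi}s(\xi)\,d\xi$ on $\R^d$ for every Borel symbol $0\le s\le1$ with bounded support. The indicator of a ball gives the Fermi ball process. The corollary also applies to the Landau levels and to weighted Bergman kernels on arbitrary domains in $\C^d$, including $\C^d$ itself.

{\it Free fermions.} Let $\mathcal H=-\Delta+W$ on $\R^d$, with $W$ smooth and bounded from below, and let $L$ be the spectral subspace of a bounded Borel set. Since $\mathcal H$ is bounded on $L$, interior elliptic estimates embed $L$ continuously into $C^\infty(\R^d)$. Hence the kernel is smooth, though in general not analytic. To check Assumption \ref{ass-uc} we add a variable, as in \cite{JL}. If $\varphi\in L$ is flat at $p$, then
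$$
u(x,t)=\sum_{k\geq0}\frac{t^{2k}}{(2k)!}\,\mathcal H^k\varphi(x)
$$
is a smooth solution of $(\partial_t^2+\Delta)u=Wu$ that is flat at $(p,0)$. By Aronszajn's theorem \cite{Ar}, a solution of such an equation that is flat at one point vanishes identically. So $\varphi=0$, and Theorem \ref{main-smooth} applies.

{\it Fast growth on the line.} Let $\Theta$ be the Blaschke product in the upper half-plane with zeros $z_n=\log n+i2^{-n}$, $n\geq1$. The model space $H^2\ominus\Theta H^2\subset L_2(\R)$ has the division property, and $\Pi(x,x)=\pi^{-1}\sum_n2^{-n}|x-z_n|^{-2}$. The integral \eqref{growth} is comparable to $\sum_n(1+\log^2n)^{-1}=\infty$. Theorem \ref{main-cont} nevertheless applies.

{\it The plane.} Theorem \ref{main-cont} applies to the space of entire functions that are square integrable with any given positive continuous weight. For a discrete example, let $L$ consist of the restrictions to $\mathbb Z+i\mathbb Z$ of the functions $f(z)e^{-|z|^2/2}\in L_2(\C)$ with $f$ entire. Cofinite subsets of this lattice have density $1>1/\pi$ and are therefore sampling sets \cite{SW}. Hence $L$ is closed and has no nonzero finitely supported elements, and Theorem \ref{main-discr} applies.

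\subsection{Outline of the argument}
The proof of Theorem \ref{main-smooth} has three steps.

{\it Step 1. Linearization.} The measure $\|u\|^2\Prob_{H\ominus u}$ is a Hermitian quadratic form in $u\in H$. So there are positive operators $M(A)$, indexed by events, with $K(p,p)\Prob^p(A)=\langle M(A)v_p,v_p\rangle$. This reflects the linearity of the annihilation operator in the fermionic description of determinantal measures \cite{Lyons,Lyt}; our proof only uses Cramer's rule.

{\it Step 2. Unique continuation.} By Step 1, the measures $K(p,p)\Prob^p$ have densities $r(p,X)$, smooth in $p$, with respect to a single measure. Almost every zero of a smooth function is flat. If $r(\cdot,X)$ is flat at $p$ for all $X\in A$, then the range of $M(A)$ consists of functions flat at $p$, and so $M(A)=0$. Thus $r>0$ almost everywhere. Analyticity is used for a related purpose in \cite{BFQ}. There it is applied to conditional kernels, whose analyticity is derived from holomorphy; we do not use conditional kernels.

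{\it Step 3. Iteration.} Induction gives Palm measures of all orders, and quasi-invariance follows as in \cite{B18}. For projections, an estimate for the insertion of a particle removes the exceptional tuples.

For Theorems \ref{main-cont} and \ref{main-discr} we keep the scheme of \cite{B18}, in which Palm subspaces differ by a rational factor and multiplying a subspace by a function multiplies the measure by a multiplicative functional. The regularization in \cite{B18}, and also in the recent paper \cite{B26}, requires $\int|g-1|^2\Pi(x,x)d\mu<\infty$, which is the source of \eqref{growth}. We control the regularization by the variance of $\sum_{x\in X}\log g(x)$ instead, and show that the division property by itself makes this variance finite at infinity.

\subsection{Organization of the paper}
Section 2 contains the background on point processes. Theorem \ref{main-smooth} is proved in Section 3. Section 4 studies spaces with the division property, and Section 5 regularizes the multiplicative functionals and proves Theorems \ref{main-cont} and \ref{main-discr}. The last two sections do not depend on Section 3.

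\section{Point processes and Palm measures}

\subsection{Determinantal measures.}
Let $\#_B(X)$ be the number of particles of $X$ in $B$; these functions generate the Borel $\sigma$-algebra of $\Conf(E)$. Put $\Omega_B=\{\#_B=0\}$ and $\Psi_g(X)=\prod_{x\in X}g(x)$. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_2$.

Let $J:H\to L_2(E,\mu)$ be the natural contraction. The operator $JJ^*$ has kernel $K$, and $\|\chi_BJ\|_2^2=\int_BK(x,x)d\mu$. By \cite{Ma,ST,So} there is a unique measure $\Prob$ with correlation functions $\rho_l$, and $\ee\Psi_g=\det(1+(g-1)JJ^*\chi_B)$ for every bounded Borel function $g$ equal to $1$ outside a bounded set $B$. Interchanging the two Hilbert--Schmidt factors, and doing the same for a closed subspace $N\subset H$ with orthogonal projection $P_N$, we get
\begin{equation}\label{laplace}
\ee_N\Psi_g=\det\big(P_NT_g|_N\big),\qquad T_g=1+J^*(g-1)J .
\end{equation}
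In particular, $\#_B$ has all exponential moments.

\subsection{Janossy densities and Palm measures.}
Hadamard's inequality gives $\rho_k(x)\le\prod_iK(x_i,x_i)$. Therefore the usual inclusion--exclusion formula \cite[Chapter 5]{DVJ} holds, with absolutely convergent series. Namely, if $B$ is bounded, $\Phi$ depends only on $X\cap B$, and $|\Phi|\le C(1+\#_B)$, then
\begin{equation}\label{janossy}
\begin{gathered}
\ee\Phi=\sum_{k\geq0}\frac1{k!}\int_{B^k}\Phi(x)\,\mathcal J_k^B(x)\,d\mu^{\otimes k}(x),\\
\mathcal J^B_k(x)=\sum_{i\geq0}\frac{(-1)^i}{i!}\int_{B^i}\rho_{k+i}(x,y)\,d\mu^{\otimes i}(y).
\end{gathered}
\end{equation}

\begin{lemma}\label{approx}
If closed subspaces $N_n$ increase and have dense union in $N$, then $\ee_{N_n}\Phi\to\ee_N\Phi$ for every such Borel function $\Phi$.
\end{lemma}
\begin{proof}
We have $K_{N_n}\to K_N$ pointwise and $K_{N_n}(x,x)\le K(x,x)$. Apply dominated convergence in \eqref{janossy}.
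\end{proof}

The theorem of Shirai and Takahashi on Palm measures \cite{ST} states that, for Borel $\Phi\geq0$,
\begin{equation}\label{campbell}
\ee\sum_{p}\Phi(p,X\setminus p)=\int\rho_l(p)\int\Phi(p,Y)\,d\Prob^p(Y)\,d\mu^{\otimes l}(p),
\end{equation}
where the sum runs over ordered $l$-tuples of distinct particles of $X$. We also use the standard fact that Lebesgue decompositions and densities for Borel families of measures can be chosen jointly measurable.

\subsection{Deletion and insertion of a particle.}
Let $\mu$ have no atoms. For a measure $\nu$ on $\Conf(E)$ define, in the spirit of \cite{HS},
\begin{align*}
D\nu(A)&=\int\sum_{x\in X}\chi_A(X\setminus\{x\})\,d\nu(X),\\
I\nu(A)&=\iint\chi_A(X\cup\{y\})\,d\mu(y)\,d\nu(X).
\end{align*}
Both operations preserve the class of countable sums of finite measures. Tonelli's theorem holds in this class, and each of its members is equivalent to a finite measure. Both operations also preserve the relation $\ll$. A particle deleted after an insertion is either the inserted particle or an old one, so, with the convention $\infty\cdot0=0$,
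\begin{equation}\label{commute}
DI\nu=\mu(E)\,\nu+ID\nu .
\end{equation}
Formula \eqref{campbell} with $l=1$ gives
\begin{equation}\label{DP}
D\Prob=\int K(p,p)\,\Prob^p\,d\mu(p).
\end{equation}

\subsection{From Palm measures to quasi-invariance.}
The next proposition is an almost-everywhere form of a criterion from \cite[Section 2]{B18}.

\begin{proposition}\label{criterion}
Let $\mu$ have no atoms. Suppose that for each natural $l\le\dim H$ there is a set of $l$-tuples of full measure on which $\rho_l>0$ and the measures $\Prob^p$ are pairwise equivalent. Then statements (2) and (3) of Theorem \ref{main-smooth} hold.
\end{proposition}
\begin{proof}
The map $F$ preserves $V$, hence each event $\{\#_V=l\}$. It acts trivially on this event if $l=0$, and the event is null if $l>\dim H$. For the other values of $l$ and for $A\subset\{\#_V=l\}$, formula \eqref{campbell} gives
\begin{equation}\label{disint}
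\Prob(A)=\frac1{l!}\int_{V^l}\rho_l(q)\,\Prob^q\{Y\in\Omega_V:Y\cup q\in A\}\,d\mu^{\otimes l}(q).
\end{equation}
Apply this to $F(A)$ and substitute $F(q)$ for $q$. Since $F$ fixes every $Y\in\Omega_V$,
$$
\Prob(F(A))=\frac1{l!}\int_{V^l}\rho_l(F(q))\,\Prob^{F(q)}\{Y\in\Omega_V:Y\cup q\in A\}\prod_ij_F(q_i)\,d\mu^{\otimes l}(q).
$$
For almost every $q$, both $q$ and $F(q)$ lie in the given set of full measure. Comparing the two integrals gives \eqref{rn}, with an almost surely positive right-hand side.

By \eqref{disint}, the joint law of $(q,Y)$ on $V^l\times\Omega_V$ is equivalent to the product of $\mu^{\otimes l}$ and one fixed Palm measure. This gives (3).
\end{proof}

\section{Equivalence of Palm measures for smooth kernels}

\subsection{An operator-valued measure.}
This subsection uses only Assumption \ref{ass-ker}. For $u\in H$ let $H\ominus u$ be the orthogonal complement of $u$, and put $Q_u=\|u\|^2\Prob_{H\ominus u}$. In particular, $Q_{v_p}=K(p,p)\Prob^p$.

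\begin{proposition}\label{povm}
There is a bounded sesquilinear map $Q$ from $H\times H$ to the space of finite complex measures on $\Conf(E)$, with the total variation norm, such that $Q(u,u)=Q_u$. Consequently, for each Borel set $A$ there is an operator $0\le M(A)\le1$ on $H$ with $Q_u(A)=\langle M(A)u,u\rangle$.
\end{proposition}
\begin{proof}
Let $g$ equal $1$ outside a bounded set, with $0<\inf g$ and $g\le1$. Then $T=T_g\geq\inf g$ is invertible. Let $u$ be a unit vector and $P$ the projection onto $\C u$. The operator $T(1-P)+P$ is block triangular for the decomposition $H=\C u\oplus(H\ominus u)$, and its diagonal blocks are $1$ and the compression of $T$ to $H\ominus u$. It also equals $T(1+(T^{-1}-1)P)$. Taking determinants and using \eqref{laplace} and homogeneity, we obtain
$$
\int\Psi_g\,dQ_u=\det T_g\cdot\langle T_g^{-1}u,u\rangle,\qquad u\in H .
$$
Define $Q(u,u')=\frac14\sum_{k=0}^3i^kQ_{u+i^ku'}$. By polarization,
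$$
\int\Psi_g\,dQ(u,u')=\det T_g\cdot\langle T_g^{-1}u,u'\rangle .
$$
Our functionals $\Psi_g$ are bounded, include $1$, are closed under multiplication and generate the Borel $\sigma$-algebra. Their integrals thus determine a finite complex measure. It follows that $Q$ is sesquilinear and $Q(u,u)=Q_u$. For unit vectors, the total variation of $Q(u,u')$ is at most $\frac14\sum_k\|u+i^ku'\|^2=2$. The last assertion holds because $0\le Q_u(A)\le\|u\|^2$.
\end{proof}

Choose an orthonormal basis $(e_k)$ of $H$ and put $m=\sum_k2^{-k}Q_{e_k}$. Since $M(A)\geq0$, we have
\begin{equation}\label{null}
m(A)=0\iff M(A)=0 .
\end{equation}
In particular, $Q(u,u')\ll m$ for all $u,u'$.

\subsection{Smooth functions and their zeros.}
Assumption \ref{ass-uc} holds for the rest of this section. It implies that $\mu$ has no atoms. The map $p\mapsto v_p$ is smooth from $U$ to $H$: inner products of its difference quotients are mixed difference quotients of $K$, so these quotients converge, and the argument can be iterated. Thus $H\subset C^\infty(U)$, and every closed subspace of $H$ inherits Assumption \ref{ass-uc}.

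\begin{lemma}\label{zeros}
A smooth function on an open subset of $U$ is flat at $\mu$-almost all of its zeros.
\end{lemma}
\begin{proof}
It suffices to treat a real function $f$ in a chart. A zero at which $f$ is not flat belongs to one of the countably many sets $\{\partial^\alpha f=0,\ \nabla\partial^\alpha f\ne0\}$, and each of them is a smooth hypersurface.
\end{proof}

\begin{lemma}\label{version}
Let $\mathbf r$ be a smooth map from an open subset of $\R^d$ to the real Banach space $L_1(m)$. Every point has a neighbourhood $O$ with a real Borel function $r$ on $O\times\Conf(E)$ that is smooth in the first variable and satisfies $\partial^\alpha r(p,\cdot)=\partial^\alpha\mathbf r(p)$ in $L_1(m)$ for all $p\in O$ and all $\alpha$.
\end{lemma}
\begin{proof}
Multiply $\mathbf r$ by a smooth cutoff that equals $1$ on $O$ and is supported in a small cube. Expand the periodic extension of the product as $\sum_{n\in\mathbb Z^d}c_ne^{in\cdot p}$. Integration by parts gives $\sum_n(1+|n|)^k\|c_n\|_{L_1(m)}<\infty$ for all $k$. Hence $\sum_n(1+|n|)^k|c_n(X)|<\infty$ for all $k$ and all $X$ outside an $m$-null set. Put $r(p,X)=\operatorname{Re}\sum_nc_n(X)e^{in\cdot p}$ outside that set and $r=0$ on it. The series can be differentiated termwise, both pointwise and in $L_1(m)$.
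\end{proof}

\subsection{Palm measures at almost every tuple.}

\begin{proposition}\label{one-point}
If $H\ne0$, then $K(p,p)>0$ and $\Prob^p\sim m\sim D\Prob$ for $\mu$-almost every $p\in U$.
\end{proposition}
\begin{proof}
By Proposition \ref{povm}, the map $\mathbf r(p)=dQ(v_p,v_p)/dm$ is smooth from $U$ to $L_1(m)$. Cover $U$ by countably many coordinate neighbourhoods as in Lemma \ref{version}. Fix one of them, $O$, with its function $r$, and put
$$
A_p=\{X:\ r(\cdot,X)\text{ is flat at }p\},\qquad p\in O .
$$
Fix $p$. The smooth function
$$
x\mapsto\langle M(A_p)v_x,v_x\rangle=\int_{A_p}\mathbf r(x)\,dm
$$
is flat at $p$, since its derivatives there equal $\int_{A_p}\partial^\alpha r(p,X)\,dm(X)=0$. Take $u\in H$ and $\varphi=M(A_p)u$. From $M(A_p)^2\le M(A_p)$ we get
$$
|\varphi(x)|^2=|\langle u,M(A_p)v_x\rangle|^2\le\|u\|^2\langle M(A_p)v_x,v_x\rangle .
$$
So $\varphi\in H$ is flat at $p$. By Assumption \ref{ass-uc}, for almost every $p$ this forces $M(A_p)=0$, that is, $m(A_p)=0$.

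By Tonelli's theorem, the pairs $(p,X)$ such that $r(\cdot,X)$ is flat at $p$ form a $\mu\otimes m$-null set. The remaining zeros of $r$ also form a null set, by Lemma \ref{zeros} applied for each $X$. Hence, for almost every $p$, the density $\mathbf r(p)$ is positive $m$-almost everywhere, which means that $K(p,p)\Prob^p\sim m$. As $m\ne0$, we have $K(p,p)>0$. Finally, \eqref{DP} gives $D\Prob\sim m$.
\end{proof}

\begin{corollary}\label{l-point}
If $l\le\dim H$, then $\rho_l(p)>0$ and $\Prob^p\sim D^l\Prob$ for almost every $l$-tuple $p$.
\end{corollary}
\begin{proof}
The case $l=1$ has been proved. Let $l<\dim H$, and let the $l$-tuple $p$ have the stated properties. Then $H(p)\ne0$. Proposition \ref{one-point}, applied to $H(p)$, gives for almost every point $y$
$$
\rho_{l+1}(p,y)=\rho_l(p)K_{H(p)}(y,y)>0,\qquad\Prob^{(p,y)}\sim D\Prob^p\sim D^{l+1}\Prob .
$$
These conditions define a Borel set of $(l+1)$-tuples, so Tonelli's theorem completes the induction.
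\end{proof}

\subsection{Subspaces of finite codimension in the projection case.}

\begin{lemma}\label{insertion}
In the projection case, let $u\in L$ be a unit vector and $N=L\ominus u$. Then $\Prob_L\ll I\Prob_N$.
\end{lemma}
\begin{proof}
Let $N_n$ be spanned by the first $n$ vectors $e_1,\dots,e_n$ of an orthonormal basis of $N$. If $\dim N<\infty$, take $n=\dim N$ and omit the limit in $n$ below. Put $\Delta=(n!)^{-1/2}\det(e_i(x_j))_{i,j=1}^n$. For $\xi\in L_2(E,\mu)$ put
$$
\Delta_\xi(x_0,\dots,x_n)=\frac1{\sqrt{n+1}}\sum_{j=0}^n(-1)^j\xi(x_j)\Delta(\hat x_j),
$$
where $\hat x_j$ is the tuple with $x_j$ omitted. The squared norm of $\Delta_\xi$ in $L_2(\mu^{\otimes(n+1)})$ is the Gram determinant of $\xi,e_1,\dots,e_n$, which is at most $\|\xi\|^2$. The particles of $\Prob_{N_n}$ and $\Prob_{N_n\oplus\C u}$ have joint densities $|\Delta|^2$ and $|\Delta_u|^2$ respectively.

Let $B$ be bounded. The Cauchy--Schwarz inequality gives
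$$
|\Delta_{\chi_Bu}|^2\le\frac{\#\{j:x_j\in B\}}{n+1}\sum_{j=0}^n\chi_B(x_j)|u(x_j)|^2|\Delta(\hat x_j)|^2 .
$$
Write $\Delta_u=\Delta_{\chi_Bu}+\Delta_{\chi_{E\setminus B}u}$ and take $L_2$-norms over the symmetric set of tuples that form a configuration in a given event $A$. We obtain
$$
\Prob_{N_n\oplus\C u}(A)^{1/2}\le(\ee_{N_n}\Phi_A)^{1/2}+\|\chi_{E\setminus B}u\|,
$$
where
$$
\Phi_A(X)=(1+\#_B(X))\int_B|u(y)|^2\chi_A(X\cup\{y\})\,d\mu(y).
$$
If $A$ depends only on the configuration in a bounded set, Lemma \ref{approx} allows us to let $n\to\infty$:
$$
\Prob_L(A)^{1/2}\le(\ee_N\Phi_A)^{1/2}+\|\chi_{E\setminus B}u\| .
$$
Since $A\mapsto\ee_N\Phi_A$ is a finite measure, the monotone class theorem extends this inequality to all Borel sets $A$. If $I\Prob_N(A)=0$, then $\ee_N\Phi_A=0$ for every $B$. Letting $B$ increase to $E$ gives $\Prob_L(A)=0$.
\end{proof}

\begin{proposition}\label{codim}
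In the projection case, $\Prob_N\sim D^l\Prob_L$ for every closed subspace $N\subset L$ of codimension $l$.
\end{proposition}
\begin{proof}
Joining $N$ to $L$ by a chain of subspaces reduces the claim to the case $N=L\ominus u$. By \eqref{null} and Proposition \ref{one-point}, $\Prob_N\ll m\sim D\Prob_L$. In the other direction, Lemma \ref{insertion} and \eqref{commute} give
$$
D\Prob_L\ll DI\Prob_N=\mu(E)\,\Prob_N+ID\Prob_N .
$$
It remains to show that $ID\Prob_N\ll\Prob_N$. If $N=0$, then $D\Prob_N=0$. Otherwise, let $\Prob_N(A)=0$ and put $A^y=\{X:X\cup\{y\}\in A\}$. Formula \eqref{campbell} for $N$ shows that $K_N(y,y)\Prob_{N(y)}(A^y)=0$ for almost every $y$. Proposition \ref{one-point} for $N$ then gives $D\Prob_N(A^y)=0$ for almost every $y$. Hence $ID\Prob_N(A)=0$.
\end{proof}

\subsection{Proofs of Theorem \ref{main-smooth}, Corollary \ref{analytic} and Proposition \ref{det-formula}.}
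Statement (1) of the theorem is contained in Corollary \ref{l-point} and Proposition \ref{codim}. Statements (2) and (3) follow from Proposition \ref{criterion}. \qed

If $K$ is real-analytic, then, locally uniformly in $x$,
$$
\|\partial^\alpha v_x\|^2=\partial_x^\alpha\partial_y^\alpha K(x,y)|_{y=x}\le C^{2|\alpha|+2}(\alpha!)^2 .
$$
So every $\varphi\in H$ is real-analytic. On a connected domain Assumption \ref{ass-uc} follows, which proves Corollary \ref{analytic}. \qed

We turn to Proposition \ref{det-formula}. The operator $J^*\chi_{B_n}J$ is a compact positive contraction. By \eqref{contr}, a vector fixed by it vanishes almost everywhere on $E\setminus B_n$, and is therefore zero by Lemma \ref{zeros} and Assumption \ref{ass-uc}. Thus $\|J^*\chi_{B_n}J\|<1$, and the series converges to $G_n(x,y)=\langle(1-J^*\chi_{B_n}J)^{-1}v_y,v_x\rangle$. In this situation Macchi's formula \cite{Ma,ST} for the Janossy densities reads
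$$
\mathcal J_k^{B_n}(x)=\det(1-J^*\chi_{B_n}J)\cdot\det\big(G_n(x_i,x_j)\big)_{i,j=1}^k .
$$
Since $F(B_n)=B_n$, the Janossy densities of $\Prob\circ F$ are $\mathcal J_k^{B_n}(F(x))\prod_ij_F(x_i)$. The $n$-th expression in the proposition is therefore the conditional expectation of $d\Prob\circ F/d\Prob$ given $X\cap B_n$. The martingale convergence theorem finishes the proof. \qed

\section{Palm subspaces and the division property}

In this section $E=\C$, and $L\subset L_2(\C,\mu)$ satisfies Assumptions \ref{ass-ker} and \ref{ass-div}. The measure $\mu$ may have atoms. If $f$ is bounded and tends to zero at infinity, then $f\Pi$ is compact, being a norm limit of the Hilbert--Schmidt operators $f\chi_B\Pi$.

\subsection{A common reference subspace.}
The quotient $h_p/h_q$ has poles. To avoid them, we obtain all Palm subspaces of order $l$ from one space by bounded multipliers. Put
\begin{gather*}
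w(x)=(1+|x|^2)^{l/2},\qquad a_p=h_p/w,\\
\mathcal M=\{\psi:\ x^k\psi\in L\text{ for }0\le k\le l\},\qquad L^{[l]}=w\mathcal M,
\end{gather*}
and give $L^{[l]}$ the norm of $L_2(\C,\mu)$.

\begin{proposition}\label{reference}
The space $L^{[l]}$ satisfies Assumptions \ref{ass-ker} and \ref{ass-div}, and $L(p)=a_pL^{[l]}$ for every $l$-tuple $p$.
\end{proposition}
\begin{proof}
We have $\|w\psi\|^2=\sum_k\binom lk\|x^k\psi\|^2$. Convergence in $L$ implies pointwise convergence on $U$, so $L^{[l]}$ is complete. The bound $|w\psi(x)|^2\le w(x)^2\Pi(x,x)\|w\psi\|^2$ now gives Assumption \ref{ass-ker}.

If $\psi\in\mathcal M$ vanishes at $y\in U$, write $\psi=(x-y)\psi_1$ with $\psi_1\in L$. The identity $x^{k+1}\psi_1=x^k\psi+yx^k\psi_1$ shows by induction that $\psi_1\in\mathcal M$. This gives Assumption \ref{ass-div}.

Clearly $h_p\mathcal M\subset L(p)$. Conversely, let $\varphi\in L(p)$. Dividing successively by $x-p_1,\dots,x-p_l$, we find $\psi$ such that $\varphi=h_p\psi$ and $\psi\prod_{i>j}(x-p_i)\in L$ for $0\le j\le l$. These $l+1$ polynomial factors span the polynomials of degree at most $l$, so $\psi\in\mathcal M$.
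\end{proof}

Call a finite set $V\subset U$ \emph{free} if $\int_{U\setminus V}|\varphi|^2d\mu>0$ for all nonzero $\varphi\in L$. If $\mu$ has no atoms, every finite set is free. The set $V$ of Theorem \ref{main-discr} is free by hypothesis.

\begin{proposition}\label{index}
Let the $l$-tuples $p,q$ lie in a free set. Then $a_p:L^{[l]}\to L(p)$ has a bounded inverse, and $L(p)$, $L(q)$ have the same codimension in $L$. In particular, $\rho_l(p)>0$ if and only if $\rho_l(q)>0$.
\end{proposition}
\begin{proof}
If $h_p\psi=0$ with $\psi\in\mathcal M\subset L$, then $\psi$ vanishes off $p$, so $\psi=0$. Thus $a_p$ is a bounded bijection onto $L(p)$. As operators into $L$, both $a_p$ and $a_q$ are injective and Fredholm. Their difference is compact, because the function $a_p-a_q$ tends to zero at infinity. Hence their indices coincide.
\end{proof}

{\bf Remark.} Suppose that $\mu$ has no atoms, $U$ is open in $\R$ or in $\C$, and $\Pi$ is smooth. The functions of $L$ that are flat at a point $p$ form a closed subspace $N$ with the division property, and $N(p)=N$. Proposition \ref{index} gives $N(q)=N$ for all $q$, so $N=0$. For smooth kernels, therefore, the division property is a special case of strong unique continuation.

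\subsection{An estimate for the commutator.}
The next lemma is a variant of the Berger--Coburn phenomenon \cite{BC}. In the Hilbert--Schmidt class it is known for bounded symbols on the classical Fock space \cite{Ba} and on doubling Fock spaces \cite{AHV}. For symbols vanishing at infinity it holds for every locally trace class projection.

\begin{lemma}\label{hankel}
If a bounded Borel function $f$ tends to zero at infinity, then $\|(1-\Pi)\bar f\Pi\|_2\le\|(1-\Pi)f\Pi\|_2$.
\end{lemma}
\begin{proof}
The operator $T=\Pi f|_L$ is compact. For $\varphi\in L$, the equality $\|f\varphi\|=\|\bar f\varphi\|$ gives
\begin{equation}\label{pyth}
\|(1-\Pi)\bar f\varphi\|^2=\|(1-\Pi)f\varphi\|^2+\|T\varphi\|^2-\|T^*\varphi\|^2 .
\end{equation}
If $\dim L<\infty$, sum this over an orthonormal basis. Otherwise let $s_1\geq s_2\geq\cdots$ be the singular values of $T$. Take a subspace $\mathcal G\subset L$ of finite dimension $k$, and let $\mathcal G_n$ be spanned by $\mathcal G$ and orthonormal eigenvectors of $TT^*$ with eigenvalues $s_1^2,\dots,s_n^2$.

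Sum \eqref{pyth} over an orthonormal basis of $\mathcal G_n$. The terms $\|T^*\varphi\|^2$ add up to at least $\sum_{i\le n}s_i^2$. By Ky Fan's maximum principle, the terms $\|T\varphi\|^2$ add up to at most $\sum_{i\le n+k}s_i^2$. Therefore
$$
\|(1-\Pi)\bar f|_{\mathcal G}\|_2^2\le\|(1-\Pi)\bar f|_{\mathcal G_n}\|_2^2\le\|(1-\Pi)f\Pi\|_2^2+ks_{n+1}^2 .
$$
Let $n\to\infty$, and then take the supremum over $\mathcal G$.
\end{proof}

Denote the chordal distance on $\C$ by
$$
\delta(x,y)=\frac{|x-y|}{\sqrt{(1+|x|^2)(1+|y|^2)}}\le1 .
$$
The following estimate replaces the hypothesis \eqref{growth}.

\begin{proposition}\label{energy}
Assumptions \ref{ass-ker} and \ref{ass-div} imply
\begin{equation}\label{chordal}
\iint\delta(x,y)^2|\Pi(x,y)|^2\,d\mu(x)\,d\mu(y)<\infty .
\end{equation}
\end{proposition}
\begin{proof}
Fix $p\in U$, and put $B=\{|x-p|\le1\}$ and $f(x)=\chi_{\C\setminus B}(x)/(x-p)$. By Proposition \ref{reference} with $l=1$, the bounded map $a_p:L^{[1]}\to L(p)$ is onto, so it has a bounded right inverse. Composing the latter with division by $w$, we get a bounded operator $Z:L(p)\to L$ with $(x-p)Z\varphi=\varphi$. For $\varphi\in L(p)$ we have $f\varphi=Z\varphi-\chi_BZ\varphi$, and hence
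$$
(1-\Pi)f\varphi=-(1-\Pi)\chi_B\Pi Z\varphi .
$$
The operator $\chi_B\Pi$ is Hilbert--Schmidt, and $L(p)$ has codimension at most one. Thus $(1-\Pi)f\Pi$ is Hilbert--Schmidt. By Lemma \ref{hankel} so is $\Pi f(1-\Pi)$, and so is their difference $f\Pi-\Pi f$. In terms of kernels,
$$
\iint|f(x)-f(y)|^2|\Pi(x,y)|^2\,d\mu(x)\,d\mu(y)<\infty .
$$
For $x,y\notin B$ we have
$$
|f(x)-f(y)|=\frac{|x-y|}{|x-p||y-p|}\geq\frac{\delta(x,y)}{1+|p|^2}.
$$
Pairs with $x\in B$ or $y\in B$ contribute at most $2\int_B\Pi(x,x)d\mu$ to \eqref{chordal}, since $\int|\Pi(x,y)|^2d\mu(y)=\Pi(x,x)$.
\end{proof}

\section{Regularization of multiplicative functionals}

In the first two subsections, $L$ is any space satisfying Assumption \ref{ass-ker} in the projection case.

\subsection{Multiplying a subspace by a function.}
The second part of the next lemma is due to Bufetov \cite{B12}.

\begin{lemma}\label{mult}
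Let $g\geq0$ be a bounded Borel function with $\|\sqrt g\varphi\|\geq c\|\varphi\|$ on $L$ for some $c>0$, and put $T_g=\Pi g|_L$. Then $\sqrt gL$, with the norm of $L_2$, satisfies Assumption \ref{ass-ker}. For every bounded $\gamma$ equal to $1$ outside a bounded set,
\begin{equation}\label{mult-det}
\ee_{\sqrt gL}\Psi_\gamma=\det\big(1+T_g^{-1}\Pi g(\gamma-1)|_L\big).
\end{equation}
If, moreover, $g=1$ outside a bounded set, then $\ee_L\Psi_g>0$ and $\Prob_{\sqrt gL}=\Psi_g\Prob_L/\ee_L\Psi_g$.
\end{lemma}
\begin{proof}
The space $\sqrt gL$ is complete, and
$$
|\sqrt g\varphi(x)|^2\le c^{-2}g(x)\Pi(x,x)\|\sqrt g\varphi\|^2 .
$$
This gives Assumption \ref{ass-ker}. We have $T_g\geq c^2$, and $\sqrt g\,T_g^{-1/2}$ maps $L$ unitarily onto $\sqrt gL$. Conjugating by this map in \eqref{laplace} gives \eqref{mult-det}. If $g=1$ outside a bounded set, then $\ee_L\Psi_g=\det T_g>0$, and \eqref{mult-det} equals $\det T_{g\gamma}/\det T_g=\ee_L(\Psi_\gamma\Psi_g)/\ee_L\Psi_g$.
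\end{proof}

\subsection{Regularization controlled by the variance.}
For a bounded real Borel function $f$ put
\begin{gather*}
\Var_\Pi(f)=\frac12\iint|f(x)-f(y)|^2|\Pi(x,y)|^2d\mu(x)\,d\mu(y),\\
\|f\|_\Pi=\sup|f|+\Var_\Pi(f)^{1/2}.
\end{gather*}
Suppose that $f$ has bounded support. Let $S_f(X)=\sum_{x\in X}f(x)$ and $\overline S_f=S_f-\ee_LS_f$. The first two correlation functions give the standard identity
$$
\ee_L\overline S_f^{\,2}=\Var_\Pi(f)=\|(1-\Pi)f\Pi\|_2^2 .
$$
Let $\mathscr D(L)$ be the closure of the set of such functions in the norm $\|\cdot\|_\Pi$. As in \cite{B18}, the linear map $f\mapsto\overline S_f\in L_2(\Prob_L)$ extends to $\mathscr D(L)$ by continuity.

For polynomial ensembles, a bound on exponential moments in terms of the variance, of the type \eqref{exp-bound} below, was proved by Breuer and Duits \cite{BD}.

\begin{proposition}\label{regular}
For $f\in\mathscr D(L)$ we have
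\begin{equation}\label{exp-bound}
\log\ee_Le^{\overline S_f}\le\tfrac12e^{2\sup|f|}\Var_\Pi(f).
\end{equation}
The map $f\mapsto e^{\overline S_f}$ is continuous from $\mathscr D(L)$ to $L_s(\Prob_L)$ for $1\le s<\infty$, and
\begin{equation}\label{tilt}
\Prob_{e^{f/2}L}=\frac{e^{\overline S_f}}{\ee_Le^{\overline S_f}}\,\Prob_L .
\end{equation}
\end{proposition}
\begin{proof}
First let $f$ have bounded support, so that \eqref{tilt} holds by Lemma \ref{mult}. The function $\phi(t)=\log\ee_Le^{t\overline S_f}$ satisfies $\phi(0)=\phi'(0)=0$. Put $a=e^{tf/2}$, and let $\Pi_t$ be the projection onto $aL$. By Lemma \ref{mult}, $\phi''(t)$ is the variance of $S_f$ under $\Prob_{aL}$, that is, $\|(1-\Pi_t)f\Pi_t\|_2^2$. The relations $\Pi_t=a\Pi a^{-1}\Pi_t$ and $(1-\Pi_t)a\Pi=0$ give
$$
(1-\Pi_t)f\Pi_t=(1-\Pi_t)\,a\,(1-\Pi)f\Pi\,a^{-1}\Pi_t .
$$
Hence $\phi''(t)\le e^{2\sup|f|}\Var_\Pi(f)$ for $0\le t\le1$, and \eqref{exp-bound} follows. Fatou's lemma extends \eqref{exp-bound} to all of $\mathscr D(L)$.

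If $f_n\to f$ in $\mathscr D(L)$, then $e^{\overline S_{f_n}}\to e^{\overline S_f}$ in probability. By \eqref{exp-bound} for $2sf_n$, the sequence is bounded in $L_{2s}$. It therefore converges in $L_s$.

Finally, choose $f_n\to f$ with bounded supports, and integrate $\Psi_\gamma$ against both sides of \eqref{tilt} for $f_n$; here $0\le\gamma\le1$, and $\gamma=1$ outside a bounded set. The right-hand sides converge to the corresponding integral for $f$, by the continuity just proved. So do the left-hand sides, by \eqref{mult-det}. Indeed, $g_n=e^{f_n}$ tends to $g=e^f$ uniformly, so $T_{g_n}^{-1}\to T_g^{-1}$ in norm and $\Pi g_n(\gamma-1)\Pi\to\Pi g(\gamma-1)\Pi$ in trace norm. This proves \eqref{tilt} for $f$.
\end{proof}

\subsection{Removing the cutoff.}

\begin{lemma}\label{cutoff}
Let $E=\C$ and let $\Pi$ satisfy \eqref{chordal}. Let $f$ be a real locally Lipschitz function with $|f(x)|\le C(1+|x|)^{-1}$ and $|\nabla f(x)|\le C(1+|x|^2)^{-1}$. Then $f\in\mathscr D(L)$, and $\theta_Rf\to f$ in $\mathscr D(L)$ as $R\to\infty$.
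\end{lemma}
\begin{proof}
The functions $\eta_R=(1-\theta_R)f$ tend to zero uniformly. The gradient of $\theta_R$ is at most $1/R$ in modulus and is supported in $\{R\le|x|\le2R\}$. Hence $|\nabla\eta_R(x)|\le C'(1+|x|^2)^{-1}$, with $C'$ independent of $R\geq1$. The distance defined by the spherical metric $|dx|/(1+|x|^2)$ is at most $\frac\pi2\delta$, so
$$
|\eta_R(x)-\eta_R(y)|\le\tfrac\pi2C'\delta(x,y).
$$
By \eqref{chordal} and dominated convergence, $\Var_\Pi(\eta_R)\to0$.
\end{proof}

\subsection{The Radon--Nikodym derivative of Palm measures.}

\begin{proposition}\label{palm-rn}
Let $L\subset L_2(\C,\mu)$ satisfy Assumptions \ref{ass-ker} and \ref{ass-div}, and let the $l$-tuples $p,q$ lie in a free set $V$. Then $\Prob^p(\Omega_V)$ and $\Prob^q(\Omega_V)$ are positive. The conditional measures $\Prob^p_V=\Prob^p(\,\cdot\,|\Omega_V)$ and $\Prob_V^q=\Prob^q(\,\cdot\,|\Omega_V)$ are equivalent, and
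$$
\frac{d\Prob_V^p}{d\Prob_V^q}=\lim_{R\to\infty}\frac{\Psi_R(p,q;\cdot)}{\int\Psi_R(p,q;Y)\,d\Prob_V^q(Y)}\qquad\text{in }L_1(\Prob_V^q).
$$
\end{proposition}
\begin{proof}
Write $\Prob_*=\Prob_{L^{[l]}}$. All functionals $\overline S_f$ below are taken with respect to $\Prob_*$. Choose $R_0\geq1$ with $V\subset\{|x|<R_0\}$, and put
$$
g_p=|a_p|^2=\prod_{i=1}^l\frac{|x-p_i|^2}{1+|x|^2},\qquad f_p=(1-\theta_{R_0})\log g_p,\qquad b_p=g_pe^{-f_p},
$$
with $f_p=0$ on $\{|x|\le R_0\}$. The function $b_p$ is bounded, equals $1$ for $|x|\geq2R_0$, and vanishes only on $p$. At infinity we have $\log g_p=O(|x|^{-1})$ and $\nabla\log g_p=O(|x|^{-2})$. By Propositions \ref{reference} and \ref{energy}, the kernel of $L^{[l]}$ satisfies \eqref{chordal}. Lemma \ref{cutoff} thus shows that $f_p\in\mathscr D(L^{[l]})$ and that $\theta_Rf_p\to f_p$ in this space.

The space $L(p)=a_pL^{[l]}$ differs from $\sqrt{b_p}\,e^{f_p/2}L^{[l]}$ by a factor of modulus one, which does not change the correlation functions. By Proposition \ref{index}, multiplication by $\sqrt{b_p}$ is bounded below on $e^{f_p/2}L^{[l]}$. Applying Proposition \ref{regular} and then Lemma \ref{mult}, we obtain
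\begin{equation}\label{palm-density}
\Prob^p=c_p\,\Psi_{b_p}\,e^{\overline S_{f_p}}\,\Prob_*,\qquad0<c_p<\infty .
\end{equation}
The same formula holds for $q$.

By \eqref{laplace}, $\Prob_*(\Omega_V)$ is the determinant of the compression of $\chi_{\C\setminus V}$ to $L^{[l]}$. This compression is the identity plus an operator of finite rank, and it is injective because $V$ is free. So $\Prob_*(\Omega_V)>0$. The densities in \eqref{palm-density} are positive on $\Omega_V$. Hence $\Prob_V^p$ and $\Prob_V^q$ are well defined and equivalent.

For $R\geq2R_0$ and $x\notin V$ we have
$$
\left|\frac{h_p}{h_q}\right|^{2\theta_R}=\left(\frac{g_p}{g_q}\right)^{\theta_R}=\frac{b_p}{b_q}\,e^{\theta_R(f_p-f_q)} .
$$
By \eqref{palm-density} for $q$, the measure $\Psi_R(p,q;\cdot)\,\Prob_V^q$ is therefore a positive multiple of
$$
\chi_{\Omega_V}\Psi_{b_p}\exp\big(\overline S_{\theta_Rf_p+(1-\theta_R)f_q}\big)\,\Prob_* .
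$$
As $R\to\infty$, we have $\theta_Rf_p+(1-\theta_R)f_q\to f_p$ in $\mathscr D(L^{[l]})$. Since $\Psi_{b_p}\in L_2(\Prob_*)$, Proposition \ref{regular} with $s=2$ shows that the last density converges in $L_1(\Prob_*)$ to $\chi_{\Omega_V}\Psi_{b_p}e^{\overline S_{f_p}}$. After normalization, then, the measures $\Psi_R(p,q;\cdot)\,\Prob_V^q$ converge to $\Prob_V^p$ in total variation. This is the asserted convergence in $L_1(\Prob_V^q)$.
\end{proof}

\subsection{Proof of Theorem \ref{main-cont}.}
Since $\mu$ has no atoms, $V=p\cup q$ is free, and $\Omega_V$ has full measure for $\Prob^p$ and $\Prob^q$. Proposition \ref{palm-rn} gives $\Prob^p\sim\Prob^q$ and \eqref{product}. The vectors $v_x$ span a dense subspace of $L$, so for $l\le\dim L$ there is an $l$-tuple at which $\rho_l$ is positive. By Proposition \ref{index}, $\rho_l$ is positive at every $l$-tuple. Proposition \ref{criterion} gives the remaining statements. \qed

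\subsection{Proof of Theorem \ref{main-discr}.}
The events $C_q$, $q\subset V$, partition the space of configurations, and $\sigma$ maps $C_q$ onto $C_{\sigma(q)}$ without moving the particles outside $V$. For empty $q$ there is nothing to prove. Let $q$ have $l\geq1$ points, and put $p=\sigma(q)$. By \eqref{campbell}, for Borel $A\subset\Omega_V$,
$$
\Prob\{X\in C_q:X\setminus q\in A\}=\rho_l(q)\,\Prob^q(A),
$$
and similarly for $p$. In particular, $\Prob(C_q)=\rho_l(q)\Prob^q(\Omega_V)$. By Propositions \ref{index} and \ref{palm-rn}, the numbers $\Prob(C_q)$ and $\Prob(C_p)$ are both zero or both positive. In the second case, the map $X\mapsto X\setminus q$ carries the restrictions of $\Prob$ and $\Prob\circ\sigma$ to $C_q$ into $\Prob(C_q)\Prob_V^q$ and $\Prob(C_p)\Prob_V^p$ respectively. By Proposition \ref{palm-rn} these measures are equivalent, and their Radon--Nikodym derivative is \eqref{product-discr}. \qed

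\end{document}
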